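\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{example}[definition]{Example}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathfrak M}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bp}{\mathbf p}
\newcommand{\bc}{\mathbf c}
\newcommand{\p}{\mathsf p}
\newcommand{\pt}{\mathsf{pt}}
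\newcommand{\vir}{\mathrm{vir}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\cEnd}{\mathcal End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{$K$-theoretic Virasoro constraints for moduli stacks of sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We formulate and prove Virasoro constraints for Euler characteristics on quasi-smooth moduli stacks of sheaves with a proper good moduli space. The underlying smooth projective variety is arbitrary, and strictly semistable sheaves are allowed. There is a constraint for every integer and every Hochschild cohomology class of the variety. The proof is an integration by parts on the derived loop stack, and it extends to modules over any smooth dg algebra. When all sheaves are stable, the constraints specialize to the cohomological ones of Bojko, Lim and Moreira.
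\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The sheaf-theoretic Virasoro constraints are universal linear relations among tautological integrals over moduli spaces of stable sheaves. Bojko, Lim and Moreira \cite[Theorem A]{BLM} proved them for bundles on curves, for torsion-free sheaves on surfaces with $h^{1,0}=h^{2,0}=0$, and conditionally for one-dimensional sheaves on those surfaces.

We show that these relations are a special case of relations in the $K$-theory of the moduli \emph{stack}. A stack containing strictly semistable sheaves has no ordinary integration map in cohomology, but it does have an Euler characteristic $\chi_\M$. In Sections \ref{sec:desc} and \ref{sec:ops} we define an algebra $\K^X$ of $K$-theoretic descendents and explicit operators $\cL_k[\eta]$ and $\cS_k[\eta]$ on it. They are indexed by an integer $k$ and a Hochschild cohomology class $\eta\in\HH^\bullet(X)$. Our main result is the following.

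\begin{thm}\label{thm:A}
Let $X$ be a smooth projective variety and let $\M$ be a moduli stack of sheaves on $X$ as in Section \ref{sec:stacks}. For instance, $\M$ can be the stack of all Gieseker semistable sheaves with any given Chern character on any curve or surface. Then
\[
\chi_\M\big(\cL_k[\eta]\,D\big)=0\qquad\text{for all }k\in\Z,\ \eta\in \HH^\bullet(X),\ D\in\K^X.
\]
For a moduli stack of rank $r$ sheaves with fixed determinant, the same holds with $\cL_k[\eta]-\frac1r\cS_k[\eta]$ in place of $\cL_k[\eta]$. In both cases the operators are realized on the whole Hochschild homology of $\M$, and the vanishing holds for every class $D$ in it, tautological or not.
\end{thm}

The operators satisfy $[\cL_k[\eta],\cL_l[\eta']]=(l-k)\cL_{k+l}[\eta\eta']$. Thus the invariants are annihilated by the Lie superalgebra $\HH^\bullet(X)\otimes\C[t^{\pm1}]\partial_t$, and in particular by the entire Witt algebra. The theorem has content even when $X$ is a point, where it gives the loop equations of the unitary matrix model (Example \ref{ex:unitary}).

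When there are no strictly semistable sheaves, Riemann--Roch and the substitution $t=e^x$ turn Theorem \ref{thm:A} into a cohomological statement. The operators below are defined in Section \ref{sec:cohops}. For $\eta=1$ they are those of \cite{BLM}.

\begin{thm}\label{thm:B}
Suppose in addition that all sheaves in $\M$ are simple and that the moduli space $M$ is projective. Then, for all $\eta\in\HH^\bullet(X)$ and all cohomological descendents $D\in\D^X$,
\[
\int_{[M]^\vir}\mathsf L_{\mathrm{wt}_0}[\eta]\,D=0 .
\]
If the determinant is fixed, we have instead $\int_{[M]^\vir}\big(\mathsf L_j[\eta]-\frac1r\mathsf S_j[\eta]\big)D=0$ for all $j\geq-1$.
\end{thm}

The case $\eta=1$ of the first statement is the Virasoro conjecture for sheaves of \cite{BLM}. It contains the three cases of \cite[Theorem A]{BLM}, without the conditions on Hodge numbers and without the wall-crossing assumption.

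Finally, the variety $X$ may be replaced by a noncommutative space.

\begin{thm}[=Theorem \ref{thm:dg}]\label{thm:C}
The $K$-theoretic constraints hold for admissible moduli stacks of modules over any smooth dg algebra $A$, for all $k\in\Z$ and $\eta\in\HH^\bullet(A)$.
\end{thm}

Admissibility (Definition \ref{def:adm}) is the finiteness condition under which we define $\chi_\M$. The setting of Theorem \ref{thm:C} includes complexes on $X$, twisted sheaves, semiorthogonal components of $D^b(X)$ and finite dg quivers.

\subsection{History}\hfill

\noindent\textbf{Virasoro constraints.}
The constraints were carried from Gromov--Witten theory to stable pairs in \cite{MOOP}. Moreira \cite{Mo} proved them for Hilbert schemes of points on regular surfaces, and van Bree \cite{vB} conjectured a higher rank version. The general formulation and the wall-crossing method are due to \cite{BLM}, which is the work closest to ours. Later, Bojko \cite{Bo} and Lim--Moreira \cite{LM} treated quivers with relations, and \cite{LM} deduced the case of one-dimensional sheaves on three del Pezzo surfaces. Wang \cite{Wa} proved the fixed determinant constraints on K3 surfaces, and Rasul \cite{Ra} studied Quot schemes on curves.

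All these results concern cohomological integrals. Virasoro operators of arbitrary negative index occur in \cite{BLM,Wa}, but they differ from ours and do not give constraints. Our odd operators are reminiscent of those of Okounkov--Pandharipande \cite{OP} for target curves.

\noindent\textbf{$K$-theory and loop stacks.}
Euler characteristics on the stack of bundles on a curve were computed by Teleman--Woodward \cite{TW}. Karpov--Moreira \cite{KM} take Euler characteristics on stacks of semistable objects as the basic invariants of their wall-crossing theory. We know of no earlier Virasoro constraints for these invariants in sheaf theory.

Our proof combines two known ideas. In matrix models, Virasoro constraints express invariance of an integral under a change of the matrix variable; see \cite{BMS} for the unitary case. Markarian \cite{Ma} and Kondyrev--Prikhodko \cite{KP}, who trace the idea to Feigin, interpret the Todd class of a smooth variety through an invariant volume form on its loop space. The trace formulas that we need are versions of the Lefschetz and Cardy formulas of \cite{BN,CW,Sh}. We include their proofs because we use them in families.

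\subsection{Moduli stacks of sheaves}\label{sec:stacks}
Let $X$ be a smooth connected projective variety over $\C$. A \emph{moduli stack of sheaves} is an open substack $\M$ of the derived stack of coherent sheaves on $X$, with fixed nonzero Chern character, such that:
\begin{enumerate}
\item $\M$ is of finite type;
\item the classical truncation of $\M$ has a proper good moduli space $M$ in the sense of \cite{Al};
\item $\Ext^{>2}(E,E)=0$ for all $E$ in $\M$.
\end{enumerate}
Fix a line bundle $L$ and $r>0$. A \emph{moduli stack with fixed determinant} is an open substack of the derived stack of rank $r$ sheaves $E$ equipped with an isomorphism $\det E\cong L$. We impose the same conditions, using traceless Ext groups in (3).

Stacks of Gieseker semistable sheaves satisfy (1) and (2), and (3) is automatic if $\dim X\leq2$. We write $\E$ for the universal sheaf on $\M\times X$ and $\pi$ for the projection to $\M$.

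\subsection{Universal sheaves and descendents}\label{sec:desc}
The loop stack $\Lambda Y$ of a derived stack $Y$ parametrizes points of $Y$ together with an automorphism. The Hochschild homology
\[\HH_\bullet(Y)=H^\bullet(\Lambda Y,\cO)\]
is a supercommutative algebra. It receives a Chern character from $K$-theory and has Adams operations $\psi^n$ for $n\in\Z$. For the variety $X$ it is $H^\bullet(X)$. In Section \ref{sec:chi} we construct a functional $\chi_\M\colon\HH_\bullet(\M)\to\C$ such that
\[\chi_\M(\ch F)=\sum_i(-1)^i\dim H^i(\M,F)\]
for every perfect complex $F$. Since $\M$ is derived, this is a virtual Euler characteristic.

\begin{definition}
Write $\lambda(F)$, for $F\in K_0(X)$, for the standard basis of the group algebra $\C[K_0(X)]$. Let $\K^X$ be the free supercommutative $\C[K_0(X)]$-algebra on symbols
\[\p_n(\gamma),\qquad n\in\Z,\ \gamma\in H^\bullet(X),\]
which are linear in $\gamma$ and have the parity of $\gamma$. Let $\bp_n\in\K^X\otimes H^\bullet(X)$ be the even element with $\int_X\bp_n\gamma=\p_n(\gamma)$. The \emph{realization} is the algebra map $\K^X\to\HH_\bullet(\M)$ given by
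\[
\bp_n\mapsto(\psi^n\otimes1)\ch(\E),\qquad \lambda(F)\mapsto\ch\big(\det\pi_*\cHom(F,\E)\big).
\]
We omit it from the notation.
\end{definition}

For example, $\p_n(\ch(F)\td_X)$ is the Chern character of $\psi^n\pi_*(\E\otimes F)$. If $H^\bullet(X)$ is spanned by algebraic classes, the numbers $\chi_\M(D)$ are therefore linear combinations of Euler characteristics of tautological complexes twisted by determinant line bundles. See \eqref{eq:elementary} for general $X$.

\subsection{Virasoro operators}\label{sec:ops}
Put $\alpha^\vee=(-1)^p\alpha$ for $\alpha\in H^{p,q}(X)$, and let $\alpha\mapsto\alpha^0$ be the projection to $H^{0,\bullet}(X)$. Set
\[\langle\alpha,\beta\rangle=\int_X\alpha\,\beta^\vee\td_X .\]
The supercommutative algebra $\HH^\bullet(X)=\Ext^\bullet_{X\times X}(\cO_\Delta,\cO_\Delta)$ acts on $H^\bullet(X)\cong H^\bullet(X,\Delta^*\cO_\Delta)$ through the functor $\Delta^*$. Its subalgebra $H^\bullet(X,\cO_X)$ acts by cup product.

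\begin{definition}\label{def:ops}
We set $\cL_k[\eta]=\cR_k[\eta]+\cT_k[\eta]$. Here $\cR_k[\eta]$ is the derivation of $\K^X$ with
\[
\bp_n\mapsto n\,\eta\bp_{n+k},\qquad\lambda(F)\mapsto\langle\eta\bp_k,\ch F\rangle\,\lambda(F),
\]
and $\cT_k[\eta]$ is multiplication by
\[
\sum_{a=0}^{k-1}\langle\eta\bp_a,\bp_{k-a}\rangle .
\]
The symbol $\sum_{a=0}^{k-1}$ means $0$ for $k=0$ and $-\sum_{a=k}^{-1}$ for $k<0$.

Let $\mathbf s=(\eta\bp_k)^0$. The operator $\cS_k[\eta]$ is the sum of the derivation
\[
\bp_n\mapsto n\,\mathbf s\,\bp_n,\qquad\lambda(F)\mapsto\langle\mathbf s\,\bp_0,\ch F\rangle\,\lambda(F)
\]
and of multiplication by $k\,\chi(\cO_X)\int_X\mathbf s\cdot\pt$.
\end{definition}

\subsection{Proof of Theorem \ref{thm:A} and other results}
A point of $\Lambda\M$ is a sheaf $E$ with an automorphism $g$, so $\Lambda\M$ is a group over $\M$. In Section \ref{sec:loops} we show that $\chi_\M$ behaves like a left Haar integral on this group: it annihilates divergences. This is a formal consequence of duality and requires no smoothness. In Section \ref{sec:proof} we apply it to the vector field
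\[g\longmapsto(1+\varepsilon\,\eta g^k)\,g .\]
This field acts on descendents by $\cR_k[\eta]$, and its divergence is $\cT_k[\eta]$. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:coh} and \ref{sec:dg}. We use neither wall-crossing nor any known case of the constraints.

\subsection{Notation and conventions}
Stacks, functors and fibre products are derived and are taken over $\C$. Evident pullbacks are omitted. Both $\tr$ and $\Tr$ denote the trace of an endomorphism of a perfect complex.

We follow the Koszul sign rule. A class of degree $j$ is a morphism out of the invertible object $\C[-j]$, and we keep this tensor factor on the left. This lets us compute with $\eta$ as though it had degree zero. Multilinear formulas in variable elements $u,v$ of a complex stand for equalities of morphisms in the homotopy category.

\subsection{Future directions}
We do not treat reduced obstruction theories in rank zero, or invariants that are equivariant for a torus acting on $X$. Strictly semistable sheaves enter here through the stack. We do not study the homology classes that Joyce attaches to them, which are the ones used in \cite{BLM}; see \cite{KM} for the relation between the two kinds of invariants.

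\section{Integration on loop stacks}\label{sec:loops}

\subsection{Loop stacks and Chern characters}
A stack is \emph{perfect} if it has affine diagonal and its quasi-coherent category is the ind-completion of its perfect complexes. We use the following facts from \cite[Section 3]{BFN}. The quotient of a quasi-projective derived scheme by a linear action of an affine algebraic group is perfect. Fibre products of perfect stacks are perfect, and external products of perfect complexes generate the quasi-coherent category of a product. Pushforward between perfect stacks preserves colimits and satisfies base change and the projection formula. In particular, the K\"unneth formula holds.

Let $Y$ be perfect, with diagonal $\Delta$, and put
\[\cA=\Delta_*\cO_Y,\qquad\cB=\Delta^*\cA .\]
We view $\Spec\cA\to Y\times Y$ as the stack of isomorphisms $y_2\to y_1$ from the second point to the first. Its restriction to the diagonal is $\Lambda Y=\Spec_Y\cB$. Subscripts $1,2$ on complexes indicate pullback from the two factors.

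The tautological automorphism $h$ on $\Lambda Y$ acts on every complex pulled back from $Y$, compatibly with morphisms and tensor products. For a perfect complex $F$ one sets $\ch F=\tr(h|F)\in\HH_\bullet(Y)$. This is additive and multiplicative. The operation $\psi^n$ is pullback along $h\mapsto h^n$.

For a smooth projective variety $Z$, the exponential map $T_Z[-1]\to\Lambda Z$ gives a natural algebra isomorphism
\[\HH_\bullet(Z)\cong\bigoplus_{p,q}H^q(Z,\Omega^p_Z)\cong H^\bullet(Z),\]
and with the usual normalization it takes $\ch$ to the ordinary Chern character \cite{KP,Ma}. The exponential turns multiplication by $n$ into the $n$-th power. Hence $\psi^n$ acts on $H^{p,q}(Z)$ by $n^p$. In particular $\alpha^\vee=\psi^{-1}\alpha$ and $\alpha^0=\psi^0\alpha$.

\subsection{The Euler characteristic}\label{sec:chi}

\begin{definition}\label{def:adm}
A stack $Y$ is \emph{admissible} if it is perfect and every perfect complex on $Y$ has finite-dimensional total cohomology.
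\end{definition}

Let $Y$ be admissible. The functor $\Gamma=\Gamma(Y,-)$ preserves colimits, so it has a right adjoint. Let $\omega$ be the value of this adjoint on $\C$. Thus $\Hom(F,\omega)=\Gamma(F)^*$, and there is a counit $\Gamma(\omega)\to\C$.

Let $S$ be perfect and let $\pi\colon S\times Y\to S$ be the projection. For every quasi-coherent complex $K$ on $S\times Y$, the counit induces an isomorphism
\begin{equation}\label{eq:duality}
\Hom(K,\cO_S\boxtimes\omega)\xrightarrow{\ \sim\ }\Hom(\pi_*K,\cO_S).
\end{equation}
Indeed, both sides take colimits in $K$ to limits. For a generator $K=G\boxtimes F$ with $G,F$ perfect, both are $\Gamma(S,G^\vee)\otimes\Gamma(F)^*$, because $\Gamma(F)$ is finite-dimensional. The same generators show that $\pi_*$ preserves perfect complexes. For $F$ perfect on $S\times Y$, applying \eqref{eq:duality} to the complexes $F\otimes\pi^*G$ gives
\begin{equation}\label{eq:duality2}
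\pi_*(F^\vee\otimes\omega)\cong(\pi_*F)^\vee .
\end{equation}

Now take $S=Y$ and $K=\cA$ in \eqref{eq:duality}. Since $\pr_{1*}\cA=\cO_Y$, the identity of $\cO_Y$ determines a morphism
\[\delta\colon\cA\to\omega_2 .\]

\begin{definition}
The functional $\chi_Y\colon\HH_\bullet(Y)\to\C$ is induced by
\[\Gamma(\cB)\xrightarrow{\ \Delta^*\delta\ }\Gamma(\omega)\longrightarrow\C .\]
\end{definition}

\begin{lemma}\label{lem:lefschetz}
Let $\phi$ be an endomorphism, of any degree, of a perfect complex $F$ on $S\times Y$. Form $\tr(\phi h)\in H^\bullet(S,\cO)\otimes\HH_\bullet(Y)$ on $S\times\Lambda Y$. Then
\[(1\otimes\chi_Y)\tr(\phi h)=\Tr(\pi_*\phi).\]
\end{lemma}

\begin{proof}
On $S\times Y\times Y$, let
\begin{equation}\label{eq:ephi}
e_\phi\colon F_1^\vee\otimes F_2\to\cA
\end{equation}
be adjoint to $\mathrm{ev}\circ(1\otimes\phi)\colon F^\vee\otimes F\to\cO$. In terms of the universal isomorphism $h\colon y_2\to y_1$, it sends $f\otimes s$ to $f(h\phi s)$. Therefore $\Delta^*e_\phi$ sends the identity section of $F^\vee\otimes F$ to $\tr(\phi h)$.

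Put $W=\pi_*F$. The composite $c=\delta e_\phi$ is a section of $F_1\otimes(F^\vee\otimes\omega)_2$. By the K\"unneth formula and \eqref{eq:duality2}, it is a section of $W\otimes W^\vee$. The left side of the lemma is obtained from $c$ by restricting to the diagonal, contracting $F$ with $F^\vee$, and applying the counit. This is the pairing which defines \eqref{eq:duality2}. So the left side is $\Tr(c)$.

As an endomorphism of $W$, the section $c$ is adjoint to a map $\pi^*W\to F$. That map is obtained by pushing $c\colon F_2\to F_1\otimes\cA\to F_1\otimes\omega_2$ forward along the second copy of $Y$ and applying the counit. By the definition of $\delta$, it is the natural map $\pi^*W\to F$ followed by $\phi$. Thus $c=\pi_*\phi$.
\end{proof}

Apply the lemma over $\Lambda S$, with $\phi$ the tautological automorphism coming from $\Lambda S$. We obtain
\begin{equation}\label{eq:grr}
(1\otimes\chi_Y)\ch F=\ch\pi_*F\quad\text{in }\HH_\bullet(S).
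\end{equation}
For $S$ a point, this says that $\chi_Y$ extends the Euler characteristic. It also shows that
\begin{equation}\label{eq:todd}
\chi_X(\alpha)=\int_X\alpha\,\td_X .
\end{equation}
Indeed, either functional gives $1$ when applied to the second factor of the tensor $\ch\cO_\Delta=\Delta_*\td_X^{-1}$, and this tensor is nondegenerate.

\subsection{Integration by parts}\label{sec:stokes}
Let $N$ be a perfect complex on $Y$ such that $N^\vee$ is connective. Let $Y[N]=\Spec_Y(\cO\oplus N^\vee)$ be the trivial square-zero extension. An \emph{infinitesimal automorphism with parameters in $N$} is a morphism $\epsilon\colon Y[N]\to\Lambda Y$ over $Y$ whose restriction to $Y$ is homotopic to the unit section.

Composing an isomorphism $y_2\to y_1$ with the automorphism $\epsilon$ of $y_1$ defines a morphism of commutative algebras on $Y\times Y$,
\[(\id,d)\colon\cA\longrightarrow\cA\oplus(N_1^\vee\otimes\cA).\]
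Hence $d$ annihilates the unit of $\cA$ and satisfies the Leibniz rule. We also write $d\colon\cB\to N^\vee\otimes\cB$ for its restriction to the diagonal.

Let $V$ be a complex on $Y$ and let $s\in H^\bullet(\Lambda Y,V)=H^\bullet(Y,V\otimes\cB)$. Then $ds$ is a morphism $N\to V$ on $\Lambda Y$, which we write as $u\mapsto d_us$. By construction, \emph{the pullback of $s$ under left translation by $\epsilon$ is $s+ds$}. The operation $d$ vanishes on sections pulled back from $Y$, commutes with morphisms $V\to V'$ defined on $Y$, and satisfies the Leibniz rule for tensor products.

\begin{proposition}\label{prop:stokes}
Let $Y$ be admissible. For all $\zeta\in H^\bullet(\Lambda Y,N)$ and $D\in\HH_\bullet(Y)$,
\[\chi_Y\big(d_\zeta D+\Tr(d\zeta)\,D\big)=0 .\]
\end{proposition}

\begin{proof}
Consider the composite
\[\partial\colon N_1\otimes\cA\xrightarrow{\ 1\otimes d\ }N_1\otimes N_1^\vee\otimes\cA\xrightarrow{\ \mathrm{ev}\ }\cA .\]
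Since $d$ annihilates the unit, the restriction of $\partial$ along $N_1\to N_1\otimes\cA$ is zero. On the other hand, the composite $N\to\pr_{1*}N_1\to\pr_{1*}(N_1\otimes\cA)$ is an isomorphism. Therefore $\pr_{1*}\partial=0$. By \eqref{eq:duality}, a morphism to $\omega_2$ is determined by its pushforward under $\pr_1$. Hence $\delta\circ\partial=0$.

Restrict this identity to the diagonal and take cohomology. The map $\Delta^*\partial$ sends a section $\zeta'$ of $N\otimes\cB$ to $\Tr(d\zeta')$. So $\chi_Y(\Tr(d\zeta'))=0$ for every $\zeta'$. Take $\zeta'=\zeta D$. The Leibniz rule gives $\Tr(d\zeta')=\Tr(d\zeta)D+d_\zeta D$.
\end{proof}

\section{Virasoro constraints on moduli stacks}\label{sec:proof}

\subsection{Traces}
Let $S$ be perfect, let $E$ be a perfect complex on $S\times X$, and put $\g=\pi_*\cEnd(E)$. From now on $h$ denotes the tautological automorphism on $\Lambda X$. Define a morphism on $S$ by
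\[\tau\colon\g\to\cO_S\otimes\HH_\bullet(X),\qquad\tau(u)=\tr(uh).\]
It is $H^\bullet(X,\cO_X)$-linear. Restriction to constant loops gives $\tau(u)^0=\tr(u)$.

A class $\eta\in\HH^\bullet(X)$ acts on $E=\pr_{2*}(E_1\otimes\cO_\Delta)$ through the factor $\cO_\Delta$. This action is natural in $E$ and compatible with tensoring by complexes on $S$. We write $\eta$ also for the resulting section of $\g$.

\begin{lemma}\label{lem:traces}
\begin{enumerate}
\item We have $\tau(uv)=\tau(vu)$ as morphisms out of $\g\otimes\g$.
\item For an endomorphism $u$ of $E$, we have $\tau(\eta u)=\eta\,\tau(u)$.
\item For endomorphisms $u$ of $E$ and $v$ of a second perfect complex $E'$,
\[\Tr\big(w\mapsto uwv\ \big|\ \pi_*\cHom(E',E)\big)=\langle\tau(u),\tau(v)\rangle .\]
\item We have $\langle\eta\alpha,\beta\rangle=(-1)^{|\eta||\alpha|}\langle\alpha,\eta\beta\rangle$ for $\alpha,\beta\in H^\bullet(X)$.
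\end{enumerate}
\end{lemma}

\begin{proof}
(1) The automorphism $h$ acts trivially on $\pi^*\g$ and commutes with the action map $\pi^*\g\otimes E\to E$. So $\tr(uvh)=\tr(uhv)=\tr(vuh)$.

(2) The morphism $e_u$ of \eqref{eq:ephi} corresponds to $u$ under the identification
\[\Hom(E_1^\vee\otimes E_2,\cO_\Delta)=\Hom\big(E,\pr_{2*}(E_1\otimes\cO_\Delta)\big).\]
Thus $e_{\eta u}=\eta\circ e_u$. Restrict to the diagonal and evaluate on the identity section.

(3) On $E\otimes E'^\vee$ the tautological automorphism is $h\otimes(h^{-1})^\vee$. By Lemma \ref{lem:lefschetz} and \eqref{eq:todd}, the left side is $\int_X\tr(uh)\tr(vh^{-1})\td_X$. Finally, $\tr(vh^{-1})=\tau(v)^\vee$.

(4) Take $S=\Lambda X\times\Lambda X$. Let $E,E'$ be the pullbacks of $\cO_\Delta$ along the two maps $S\times X\to X\times X$, and let $u,v$ be the tautological automorphisms coming from the two factors of $S$. Then $\tau(u)$ and $\tau(v)$ are two independent copies of the nondegenerate tensor $\ch\cO_\Delta$. By naturality, $w\mapsto\eta uwv$ and $w\mapsto uw\eta v$ agree. Now apply (2) and (3).
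\end{proof}

\subsection{Descendent invariants}
Let $\M$ be a moduli stack as in Section \ref{sec:stacks}, with or without fixed determinant.

\begin{lemma}\label{lem:adm}
The stack $\M$ is admissible.
\end{lemma}

\begin{proof}
For $m\gg0$, the complex $W=\pi_*\E(m)$ is a vector bundle of some rank $\rho>0$. Its frame bundle $R$ is a derived scheme. The truncation of $R$ is open in a Quot scheme, or quasi-affine over such an open set if the determinant is fixed. The line bundle $\det\pi_*\E(m')$ is equivariant and ample for $m'\gg m$. So $\M=[R/\mathrm{GL}_\rho]$ is perfect.

By condition (3), $\M$ is quasi-smooth, so its structure sheaf is bounded. A perfect complex therefore has finitely many cohomology sheaves, each coherent on the truncation. Pushforward to the good moduli space is exact and preserves coherence \cite[Theorem 4.16]{Al}. Since $M$ is proper, the cohomology is finite-dimensional.
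\end{proof}

The presentation as a quotient uses only condition (1). It also shows that perfect complexes on $\M$ and $\M\times X$ have finite resolutions by vector bundles. We use such a resolution to define the $K$-theory class $\psi^n\E$, whose Chern character is $(1\otimes\psi^n)\bp_n$. Let $\E_i$ be the pullback of $\E$ to $\M\times X^l$ from the $i$-th copy of $X$. Then \eqref{eq:grr} gives
\begin{equation}\label{eq:elementary}
(\chi_\M\otimes\psi^{n_1}\otimes\cdots\otimes\psi^{n_l})(\bp_{n_1}\boxtimes\cdots\boxtimes\bp_{n_l})=\ch\Big(\pr_{X^l*}\bigotimes_{i=1}^l\psi^{n_i}\E_i\Big).
\end{equation}
When all $n_i\ne0$, the maps $\psi^{n_i}$ are invertible on $H^\bullet(X)$. In that case \eqref{eq:elementary} expresses $\chi_\M\big(\prod_i\p_{n_i}(\gamma_i)\big)$ through an ordinary Chern character on $X^l$.

\subsection{Proof of Theorem \ref{thm:A}}\label{sec:proofA}
Let $\g=\pi_*\cEnd(\E)$. Its dual is connective, since sheaves have no negative Ext groups. Let $g\in H^0(\Lambda\M,\g)$ be the tautological automorphism of $\E$ coming from $\Lambda\M$. Then $\ch\E=\tr(gh)$, and hence
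\[\bp_n=\tau(g^n).\]

\smallskip\noindent\emph{Step 1: the infinitesimal automorphism.}
Suppose first that the determinant is not fixed. Regard an endomorphism $\theta$ of $\g$ as a section of $\g^\vee\otimes\g$. Then $1+\theta$ is an automorphism of $\E$ over $\M[\g]$. It therefore defines an infinitesimal automorphism $\epsilon$ of $\M$ with parameters in $\g$.

The automorphism $\epsilon$ acts on every perfect complex $G$ on $\M$ or $\M\times X$, say by $1+\theta_G$. We have
\begin{equation}\label{eq:det}
\theta_{\det G}=\tr\theta_G ,
\end{equation}
because this holds for vector bundles and both sides are additive in exact triangles. We take $\theta=\id$.

If the determinant is fixed, we take instead
\[\theta(u)=u-\tfrac1r\tr(u).\]
We first construct $\epsilon$ on a finite type open substack of the stack of sheaves containing the image of $\M$. By \eqref{eq:det}, its action on $\det\E$ is homotopic to the identity. A choice of homotopy lifts it to a morphism $\M[\g]\to\Lambda\M$ over $\M$. The restriction of this lift to $\M$ acts trivially on $\E$. Dividing by this restriction gives an infinitesimal automorphism of $\M$ which acts on $\E$ by $1+\theta$.

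\smallskip\noindent\emph{Step 2: derivatives.}
In both cases, left translation by $\epsilon$ replaces $g$ by $(1+\theta)g$. So $d_ug=\theta(u)g$, and the Leibniz rule gives
\begin{equation}\label{eq:dgn}
d_u(g^n)=\sum_{a=0}^{n-1}g^a\,\theta(u)\,g^{n-a}\qquad\text{for all }n\in\Z .
\end{equation}
The morphism $\tau$ is defined on $\M$, so it commutes with $d$. By Lemma \ref{lem:traces}(1),
\begin{equation}\label{eq:dp}
d_u\bp_n=n\,\tau\big(\theta(u)g^n\big).
\end{equation}
The function $\lambda(F)$ is the action of the tautological automorphism on a determinant line bundle. By \eqref{eq:det} and Lemma \ref{lem:traces}(3), every section $u$ of $\g$ over $\Lambda\M$ satisfies
\begin{equation}\label{eq:dlambda}
d_u\lambda(F)=\Tr\big(\theta(u)\,\big|\,\pi_*\cHom(F,\E)\big)\,\lambda(F)=\langle\tau(\theta(u)),\ch F\rangle\,\lambda(F).
\end{equation}

\smallskip\noindent\emph{Step 3: the vector field.}
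Put $\zeta=\eta g^k\in H^\bullet(\Lambda\M,\g)$. Suppose that the determinant is not fixed. By \eqref{eq:dp}, \eqref{eq:dlambda} and Lemma \ref{lem:traces}(2), the derivation $d_\zeta$ acts on descendents by $\cR_k[\eta]$. Since $d\eta=0$, equation \eqref{eq:dgn} and Lemma \ref{lem:traces} give
\[
\Tr(d\zeta)=\sum_{a=0}^{k-1}\Tr\big(u\mapsto\eta g^aug^{k-a}\big)=\sum_{a=0}^{k-1}\langle\eta\bp_a,\bp_{k-a}\rangle=\cT_k[\eta].
\]
Thus the operator $d_\zeta+\Tr(d\zeta)$ on $\HH_\bullet(\M)$ realizes $\cL_k[\eta]$. By Lemma \ref{lem:adm} and Proposition \ref{prop:stokes}, $\chi_\M$ vanishes on its image.

\smallskip\noindent\emph{Step 4: fixed determinant.}
Now $\theta(\zeta)=\zeta-\frac1r\mathbf s$, where $\mathbf s=\tr\zeta=(\eta\bp_k)^0$. By \eqref{eq:dp} and \eqref{eq:dlambda}, $d_\zeta$ acts on descendents as $\cR_k[\eta]$ minus $\frac1r$ times the derivation part of $\cS_k[\eta]$. By \eqref{eq:dgn},
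\[\Tr(d\zeta)=\cT_k[\eta]-\tfrac kr\Tr\big(u\mapsto\zeta\tr(u)\big).\]
The last endomorphism factors through $\cO\otimes H^\bullet(X,\cO_X)$. By cyclicity of the trace, its trace equals that of multiplication by $\mathbf s$ on $\cO\otimes H^\bullet(X,\cO_X)$. The components of $\mathbf s$ in $H^{>0}(X,\cO_X)$ act by strictly triangular matrices. So this trace is $\chi(\cO_X)\int_X\mathbf s\cdot\pt$.

Hence $d_\zeta+\Tr(d\zeta)$ realizes $\cL_k[\eta]-\frac1r\cS_k[\eta]$, and Proposition \ref{prop:stokes} completes the proof.\qed

\subsection{Bracket relations and examples}

\begin{proposition}
On $\K^X$ we have $[\cL_k[\eta],\cL_l[\eta']]=(l-k)\,\cL_{k+l}[\eta\eta']$.
\end{proposition}

\begin{proof}
For the derivations $\cR_k[\eta]$, the relation is immediate on generators. Define a linear map on Laurent polynomials by $P_\eta(t^as^b)=\langle\eta\bp_a,\bp_b\rangle$, and let $\nabla_k=t^{k+1}\partial_t+s^{k+1}\partial_s$. Lemma \ref{lem:traces}(4) gives $\cR_k[\eta]P_{\eta'}(f)=P_{\eta\eta'}(\nabla_kf)$. Moreover,
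\begin{equation}\label{eq:Tk}
\cT_k[\eta]=P_\eta\Big(\frac{t^k-s^k}{t/s-1}\Big)=P_\eta\big(\nabla_k\log(1-s/t)\big).
\end{equation}
The claim now follows from $[\nabla_k,\nabla_l]=(l-k)\nabla_{k+l}$.
\end{proof}

\begin{example}\label{ex:unitary}
Let $X$ be a point and $\M=B\mathrm{GL}_r$. Then $\bp_n=\tr g^n$, and $\chi_\M$ is the Haar integral over $\mathrm U(r)$. For a polynomial $D$ in the $\bp_n$, Theorem \ref{thm:A} reads
\[\int_{\mathrm U(r)}\Big(\sum_nn\,\bp_{n+k}\frac{\partial D}{\partial\bp_n}+\sum_{a=0}^{k-1}\bp_a\bp_{k-a}\,D\Big)\,dg=0 .\]
\end{example}

\begin{example}
Let $\M$ be the stack of semistable rank two bundles with trivialized determinant on a curve $C$ of genus $g_C$. It contains strictly semistable bundles. Put
\[\Theta=\lambda(\cO_C)^{-1},\qquad U=\p_1(\pt)=\ch\E_x,\qquad I=\p_1(1)=\ch\pi_*(\E\otimes K_C^{1/2}).\]
Since $\det\E$ is trivial, $\bp_0=2$ and $\p_2(\pt)=U^2-2$. The constraint with $k=1$, $\eta=1$ and $D=\Theta^\ell U$ is
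\[2(\ell+2)\,\chi_\M(\Theta^\ell UI)=(4-3g_C)\,\chi_\M(\Theta^\ell U^2)-4\,\chi_\M(\Theta^\ell).\]
It holds at every level $\ell\in\Z$, including the negative ones.
\end{example}

\section{From $K$-theory to cohomology}\label{sec:coh}

\subsection{Cohomological Virasoro operators}\label{sec:cohops}
Following \cite{BLM}, let $\D^X$ be the free supercommutative algebra on symbols $\ch^{\mathrm H}_i(\gamma)$, for $i\geq0$, which are linear in $\gamma\in H^\bullet(X)$. We complete it with respect to the sum of the indices $i$. Define even elements of $\D^X\otimes H^\bullet(X)$ by
\[\int_X\bc_i\,\gamma=\ch^{\mathrm H}_i(\gamma),\qquad\bc(f)=\sum_{i\geq0}f^{(i)}(0)\,\bc_i\quad\text{for }f\in\C[[x]].\]
Let $Q_\eta\colon\C[[x,y]]\to\D^X$ be the continuous linear map with
\[Q_\eta\big(f_1(x)f_2(y)\big)=\langle\eta\,\bc(f_1),\bc(f_2)\rangle .\]

For $v\in\C[[x]]$, let $\mathsf R_v[\eta]$ be the derivation $\bc(f)\mapsto\eta\,\bc(vf')$, and put
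\[\mathsf L_v[\eta]=\mathsf R_v[\eta]+Q_\eta\Big(\frac{v(x)-v(y)}{x-y}\Big).\]
Let $\mathsf S_v[\eta]$ be the sum of the derivation $\bc(f)\mapsto(\eta\,\bc(v))^0\,\bc(f')$ and of multiplication by $\chi(\cO_X)\int_X(\eta\,\bc(v'))\cdot\pt$. An integer index $j\geq-1$ stands for $v=x^{j+1}$, and we omit $[\eta]$ when $\eta=1$. Finally, set
\[\mathsf L_{\mathrm{wt}_0}[\eta]=\sum_{j\geq-1}\frac{(-1)^j}{(j+1)!}\,\mathsf L_j[\eta]\,\mathsf R_{-1}^{j+1}.\]

For $\eta=1$ these are the operators of \cite[Section 2]{BLM}. Indeed, since $\bc(x^i)=i!\,\bc_i$, we have
\[\mathsf R_j\bc_i=i(i+1)\cdots(i+j)\,\bc_{i+j},\qquad\mathsf L_j-\mathsf R_j=\sum_{a+b=j}a!\,b!\int_X\bc_a^\vee\,\bc_b\td_X .\]
The operator $\mathsf S_j$ is written in \cite[Section 2.8]{BLM} as
\[(j+1)!\sum\mathsf R_{-1}[\gamma^L]\circ\ch^{\mathrm H}_{j+1}(\gamma^R).\]
The sum runs over the K\"unneth components $\gamma^L\otimes\gamma^R$ of the diagonal with $\gamma^L\in H^{0,\bullet}(X)$, and $\mathsf R_{-1}[\gamma^L]$ sends $\ch^{\mathrm H}_i(\gamma)$ to $\ch^{\mathrm H}_{i-1}(\gamma^L\gamma)$. The Leibniz rule and the identity $\sum\gamma^L\gamma^R=\chi(\cO_X)\pt$ turn this into our expression.

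\subsection{Conjugation by the Todd class}
Let $\K^X_\circ\subset\K^X$ be the subalgebra generated by the $\p_n(\gamma)$. We give $\p_n(\gamma)$ \emph{weight} $n$. Define an algebra map
\[\kappa\colon\K^X_\circ\to\D^X,\qquad\bp_n\mapsto\bc(e^{nx}),\]
and an invertible element
\[\mathsf{td}=\exp\Big(-Q_1\Big(\log\frac{x-y}{1-e^{y-x}}\Big)\Big)\in\D^X .\]

\begin{lemma}\label{lem:conj}
For $v=e^{kx}$ and $D\in\K^X_\circ$,
\[
\mathsf L_v[\eta]\big(\kappa(D)\,\mathsf{td}\big)=\kappa(\cL_k[\eta]D)\,\mathsf{td},\qquad
\mathsf S_v[\eta]\big(\kappa(D)\,\mathsf{td}\big)=\kappa(\cS_k[\eta]D)\,\mathsf{td}.
\]
\end{lemma}

\begin{proof}
By the definitions, $\mathsf R_v[\eta]\kappa=\kappa\cR_k[\eta]$ and $\mathsf S_v[\eta]\kappa=\kappa\cS_k[\eta]$. Lemma \ref{lem:traces}(4) gives $\mathsf R_v[\eta]Q_1(f)=Q_\eta\big((v(x)\partial_x+v(y)\partial_y)f\big)$. Hence
\[
\frac{\mathsf R_v[\eta]\,\mathsf{td}}{\mathsf{td}}=-Q_\eta\Big(\frac{v(x)-v(y)}{x-y}\Big)+Q_\eta\Big(\frac{v(x)-v(y)}{e^{x-y}-1}\Big).
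\]
The first term cancels the multiplication part of $\mathsf L_v[\eta]$. The second is $\kappa(\cT_k[\eta])$, by \eqref{eq:Tk} with $t=e^x$ and $s=e^y$. This proves the first identity.

The involution $\vee$ is multiplicative and fixes $H^{0,\bullet}(X)$. So the derivation part of $\mathsf S_v[\eta]$ sends $Q_1(f)$ to a linear function of $(\partial_x+\partial_y)f$. It therefore annihilates $\mathsf{td}$, which proves the second identity.
\end{proof}

\subsection{Virtual Riemann--Roch}
Assume now the hypotheses of Theorem \ref{thm:B}. Then $\M$ is a gerbe over a quasi-smooth derived scheme $\mathbf M$ with truncation $M$. Its group is $\mathbb G_m$, or $\mu_r$ if the determinant is fixed. In the second case, weights are read modulo $r$. The derived structure induces the usual virtual class \cite{STV}. Up to trivial summands, the virtual tangent class $T^\vir$ pulls back to $-\g$.

Let $W=\pi_*\E(m)$ and $\rho$ be as in Lemma \ref{lem:adm}. In the $\mu_r$ case, $H^\bullet(\M)=H^\bullet(M)$. In the $\mathbb G_m$ case, $H^\bullet(\M)=H^\bullet(M)[c_1(W)]$, and we project to $H^\bullet(M)$ by setting $c_1(W)=0$. In this way complexes on $\M\times X^l$ have topological Chern characters $\ch^{\mathrm{top}}$ in $H^\bullet(M\times X^l)$.

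The realization $\xi\colon\D^X\to H^\bullet(M)$ of \cite{BLM} is given by
\[\xi(\bc_i)=\sum_p\big(\text{component of }\ch^{\mathrm{top}}_{i+p}(\E)\text{ in }H^\bullet(M)\otimes H^{p,\bullet}(X)\big).\]
It is implicit in all integrals over $[M]^\vir$. In the $\mathbb G_m$ case, the choice of $W$ only normalizes the rational universal sheaf. It does not affect the realization of $\ker\mathsf R_{-1}$ \cite[Section 2.4]{BLM}. This kernel contains the image of $\mathsf L_{\mathrm{wt}_0}[\eta]$, because $[\mathsf R_{-1},\mathsf L_j[\eta]]=(j+1)\mathsf L_{j-1}[\eta]$.

We need three properties of $\xi$. First, for $\gamma\in H^{p,q}(X)$ the class $\xi(\ch_i^{\mathrm H}(\gamma))$ has degree $2i-p+q$. If $i>0$ and this degree is zero, then $p\neq q$ and the class vanishes. Hence $\xi$ annihilates all monomials whose sum of indices is large. In other words, $\xi$ is continuous.

Second, $\psi^\rho\E\otimes(\det W)^{-1}$, or $\psi^r\E$ in the $\mu_r$ case, descends to $M\times X$. So $\ch^{\mathrm{top}}_j(\E)$ is a class of type $(j,j)$ for the mixed Hodge structure. The Hodge numbers of $H^\bullet(M)$ lie in nonnegative bidegrees \cite{De}. It follows that $\ch^{\mathrm{top}}_j(\E)$ has no component along $H^{p,\bullet}(X)$ with $p>j$. Therefore
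\begin{equation}\label{eq:adams}
(1\otimes\psi^n)\,\xi\kappa(\bp_n)=\sum_jn^j\ch_j^{\mathrm{top}}(\E)=\ch^{\mathrm{top}}(\psi^n\E).
\end{equation}

Third, Grothendieck--Riemann--Roch and \eqref{eq:adams} for $n=\pm1$ give $\ch^{\mathrm{top}}(\g)=\xi Q_1(e^{x-y})$. The class $\xi Q_1(x^ay^b)$ has degree $2(a+b)$, so $j!\ch^{\mathrm{top}}_j(\g)=\xi Q_1((x-y)^j)$. Consequently
\[\xi(\mathsf{td})=\td(T^\vir).\]

\begin{lemma}\label{lem:rr}
If $D\in\K^X_\circ$ has weight zero, then $\chi_\M(D)=\int_{[M]^\vir}\kappa(D)\,\mathsf{td}$.
\end{lemma}

\begin{proof}
We use the virtual Riemann--Roch theorem \cite{FG,Kh}. It states that, for $Z$ smooth and projective and $G$ perfect on $\mathbf M\times Z$,
\[\ch(\pr_{Z*}G)=\int_{[M]^\vir}\ch^{\mathrm{top}}(G)\td(T^\vir)\quad\text{in }H^\bullet(Z).\]

Let $D=\prod_{i=1}^l\p_{n_i}(\gamma_i)$, and assume first that all $n_i\neq0$. The class $G=\bigotimes_i\psi^{n_i}\E_i$ has weight zero, so it descends to $\mathbf M\times X^l$. Apply the theorem to $G$, and use \eqref{eq:elementary} on the left and \eqref{eq:adams} on the right. Cancelling the invertible operators $\psi^{n_i}$ on $H^\bullet(X)$ gives the claim.

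It remains to remove the factors $\p_0(\gamma)$. Put $w=\rho^{-1}\p_{-1}(\ch(\cO_X(m))\td_X)$. This element has weight $-1$ and is realized as $\rho^{-1}\ch W^\vee$. It suffices to show that, for $N\gg0$,
\begin{equation}\label{eq:p0}
\sum_{n=0}^N(-1)^n\binom Nn\,w^n\,\bp_n=0
\end{equation}
in both realizations. This relation expresses $\p_0(\gamma)$ as a weight zero polynomial in generators with nonzero index.

In $H^\bullet(M)$, the class $\xi\kappa(w)$ is $1$ plus a nilpotent. Hence $\xi\kappa(w^n\bp_n)$ is polynomial in $n$, and its finite differences of high order vanish. This is \eqref{eq:p0} in cohomology.

In Hochschild homology, the left side of \eqref{eq:p0} is $\tau(\nu^N)$, where $\nu=1-wg\in H^0(\Lambda\M,\g)$. At a field-valued point of $\Lambda\M$, the automorphism $g$ is a scalar and $w$ is its inverse. So $\nu$ vanishes at that point. Thus the colimit of $\g\xrightarrow{\nu}\g\xrightarrow{\nu}\cdots$ on $\Lambda\M$ has zero fibre at every field-valued point. The truncation of $\Lambda\M$ is noetherian, so the restriction of the colimit to it is zero. The colimit is bounded above, so it is itself zero. Since cohomology on $\Lambda\M$ commutes with filtered colimits, $\nu^N=0$ for $N\gg0$.
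\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For any $r\geq1$, the series $e^{nx}$ with $n\in r\Z$ span a dense subspace of $\C[[x]]$. Hence the elements $\Phi=\kappa(D)\,\mathsf{td}$, with $D$ a monomial in the $\p_n(\gamma)$ for $n\in r\Z$, span a dense subspace of $\D^X$. All our operators are continuous, and so is $\xi$. It is therefore enough to test the constraints on these elements.

Suppose that the determinant is not fixed, and let $D$ be a monomial of weight $-k$. Then $\mathsf R_{-1}\Phi=-k\Phi$. By Lemma \ref{lem:conj},
\[
\mathsf L_{\mathrm{wt}_0}[\eta]\,\Phi=-\sum_{j\geq-1}\frac{k^{j+1}}{(j+1)!}\,\mathsf L_j[\eta]\,\Phi=-\mathsf L_{e^{kx}}[\eta]\,\Phi=-\kappa(\cL_k[\eta]D)\,\mathsf{td}.
\]
The element $\cL_k[\eta]D$ has weight zero. By Lemma \ref{lem:rr} and Theorem \ref{thm:A}, the integral of the right side vanishes.

If the determinant is fixed, take $k\in r\Z$ and $D$ of weight divisible by $r$. The same three results give
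\[\int_{[M]^\vir}\big(\mathsf L_v[\eta]-\tfrac1r\mathsf S_v[\eta]\big)\Phi=0\]
for $v=e^{kx}$. The left side is linear and continuous in $v$. So it vanishes for all $v\in\C[[x]]$, and in particular for $v=x^{j+1}$.
\end{proof}

\section{Smooth dg algebras}\label{sec:dg}

The proof of Theorem \ref{thm:A} used $X$ only through the trace identities of Lemma \ref{lem:traces}. We now prove their noncommutative versions.

Let $B$ be a dg algebra and put $B^e=B\otimes B^{\mathrm{op}}$. For a bimodule $K$, write $\HH(B,K)=B\otimes_{B^e}K$. Hochschild cohomology $\HH^\bullet(B)=\Ext^\bullet_{B^e}(B,B)$ acts on $\HH_\bullet(B)=H^\bullet(\HH(B,B))$ through the coefficient bimodule.

Let $E$ be a left $B$-module in perfect complexes on a perfect stack $S$. We have $\cEnd_B(E)=\cHom_{B^e}(B,E\otimes E^\vee)$, and we write $\hat u$ for the bimodule map corresponding to $u$. For $\gamma\in\HH_\bullet(B)$, let $\tau_\gamma(u)$ be the image of $\gamma$ under
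\[\HH(B,B)\xrightarrow{\ \hat u\ }\HH(B,E\otimes E^\vee)=E^\vee\otimes_BE\xrightarrow{\ \mathrm{ev}\ }\cO_S .\]
This defines a morphism $\tau_\gamma\colon\cEnd_B(E)\to\cO_S$.

Now let $A$ be smooth, meaning that $A$ is perfect over $A^e$. Then $A^!=\Hom_{A^e}(A,A^e)$ is a perfect right $A^e$-module. Using the canonical identification $\HH_\bullet(A^{\mathrm{op}})=\HH_\bullet(A)$, we write
\[\ch(A^!)=\sum_t\gamma_t^L\otimes\gamma_t^R\in\HH_\bullet(A)\otimes\HH_\bullet(A).\]

\begin{lemma}\label{lem:dg}
\begin{enumerate}
\item We have $\tau_\gamma(uv)=\tau_\gamma(vu)$, and $\tau_\gamma(\eta u)=\tau_{\eta\gamma}(u)$ for $\eta\in\HH^\bullet(B)$.
\item For a perfect right $B$-module $P$, we have $\tau_{\ch P}(u)=\Tr(u\,|\,P\otimes_BE)$.
\item For $B=A$, the complex $\cEnd_A(E)$ is perfect, and
\[\Tr\big(w\mapsto uwv\,\big|\,\cEnd_A(E)\big)=\sum_t\tau_{\gamma_t^L}(u)\,\tau_{\gamma_t^R}(v).\]
\end{enumerate}
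\end{lemma}

\begin{proof}
(1) We have $\widehat{uv}=(u\otimes1)\hat v$ and $\widehat{vu}=(1\otimes u^\vee)\hat v$. These give the same map after evaluation. The second identity follows from $\widehat{\eta u}=\hat u\circ\eta$.

(2) Let $P^\vee=\Hom_B(P,B)$. The evaluation $P^\vee\otimes P\to B$ gives a map
\[P\otimes_BK\otimes_BP^\vee\to\HH(B,K),\]
which is natural in $K$. For $K=B$ it sends $\id_P$ to $\ch P$, by the definition of the Chern character. For $K=E\otimes E^\vee$ its source is $\cEnd(P\otimes_BE)$, and its composite with $\mathrm{ev}$ is the trace. The map $\hat u$ sends $\id_P$ to $\id_P\otimes u$. The claim follows by naturality.

(3) We have $\cEnd_A(E)=A^!\otimes_{A^e}(E\otimes E^\vee)$, which is perfect. The endomorphism in question is induced by $u\otimes v^\vee$. By (2) for $B=A^e$, its trace is $\tau_{\ch(A^!)}(u\otimes v^\vee)$. Each map in the definition of $\tau$ is compatible with tensor products of algebras and modules. The definition is also unchanged when $(A,E,v)$ is replaced by $(A^{\mathrm{op}},E^\vee,v^\vee)$. This gives the formula.
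\end{proof}

Consider the derived stack of $A$-modules that are perfect over the base \cite{TV}. Let $\M$ be an admissible open substack whose points have no negative self-extensions. By the second half of the proof of Lemma \ref{lem:adm}, admissibility holds whenever $\M$ is perfect, quasi-smooth and of finite type, and has a proper good moduli space.

Let $\E$ be the universal module and $g$ its tautological automorphism over $\Lambda\M$. Define
\[\p_n(\gamma)=\tau_\gamma(g^n)\in\HH_\bullet(\M),\qquad n\in\Z,\ \gamma\in\HH_\bullet(A).\]
By Lemma \ref{lem:dg}(2), $\p_n(\ch P)=\psi^n\ch(P\otimes_A\E)$.

\begin{theorem}\label{thm:dg}
For every $k\in\Z$ and $\eta\in\HH^\bullet(A)$, there is a derivation $\cR_k[\eta]$ of $\HH_\bullet(\M)$ with $\cR_k[\eta]\,\p_n(\gamma)=n\,\p_{n+k}(\eta\gamma)$ such that, for all $D\in\HH_\bullet(\M)$,
\[
\chi_\M\Big(\cR_k[\eta]D+\sum_{a=0}^{k-1}\sum_t\p_a(\eta\gamma_t^L)\,\p_{k-a}(\gamma_t^R)\,D\Big)=0 .
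\]
\end{theorem}

\begin{proof}
The complex $\g=\cEnd_A(\E)$ is perfect, and its dual is connective. As in Section \ref{sec:proofA}, the identity of $\g$ defines an infinitesimal automorphism of $\M$ with $d_ug=ug$. So \eqref{eq:dgn} holds with $\theta=\id$.

Put $\zeta=\eta g^k$ and $\cR_k[\eta]=d_\zeta$. Lemma \ref{lem:dg}(1) gives
\[d_\zeta\,\p_n(\gamma)=n\,\tau_\gamma(\eta g^{n+k})=n\,\p_{n+k}(\eta\gamma).\]
By Lemma \ref{lem:dg}(1) and (3), $\Tr(d\zeta)=\sum_{a=0}^{k-1}\sum_t\p_a(\eta\gamma_t^L)\,\p_{k-a}(\gamma_t^R)$. The theorem follows from Proposition \ref{prop:stokes}.
\end{proof}

\end{document}
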